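\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\CS{\mathcal{S}}
\def\CH{\mathcal{H}}
\def\Om{\Omega}
\def\La{\Lambda}
\def\lam{\lambda}

\begin{document}

\title{\bf Weighted Models and Free Actions on Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rank conjecture asserts that $(\Z/p)^r$ can act freely on a product of $k$ spheres only if $r\le k$. For odd spheres of dimensions $n_1\le\dots\le n_k$, we prove it whenever $p>\sum_j\lfloor n_j/n_1\rfloor$. In particular, it holds for all $p>k$ when $n_k<2n_1$. For spheres of arbitrary parity with $2\le n_1$ and $n_k\le\rho\,n_1$, we show that $r$ is at most the number of odd spheres once $p>4\rho k^2+1$. Thus, for spheres of comparable dimensions, the prime need only exceed a polynomial in $k$. The proofs use an equivariant Sullivan model filtered by a weight which counts multiplications rather than degrees. The conjecture for arbitrary dimensions and small odd primes is not settled here.
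\end{abstract}

\tableofcontents

\section{Introduction}

A cyclic group of prime order $p$ acts freely on every odd-dimensional sphere, and Smith \cite{Smith} showed that $(\Z/p)^2$ acts freely on no sphere. Taking products, we obtain a free action of $(\Z/p)^k$ on any product of $k$ odd spheres. The \textit{rank conjecture} says that one cannot do better: if $E=(\Z/p)^r$ acts freely on a finite complex
\begin{align}\label{product}
X\simeq S^{n_1}\times\dots\times S^{n_k},\qquad n_1\le\dots\le n_k,
\end{align}
then $r\le k$. For odd $p$, one expects the sharper bound $r\le k_o$, where $k_o$ is the number of odd $n_j$. We will write $d=n_1+\dots+n_k$.

The case of two spheres is due to Conner \cite{Conner} and Heller \cite{Heller}. Spheres of equal dimensions were treated by Carlsson \cite{Carlsson} and Adem--Browder \cite{AB}. Okutan--Yal\c{c}{\i}n \cite{OY} proved the conjecture for homologically trivial actions when the dimensions are sufficiently large compared with their differences, and Hanke \cite{Hanke} proved that $r\le k_o$ when $p>3d$. Recently, VandeBogert \cite{V} settled the case $p=2$. He also announced joint work with Walker which gives $r\le k(p-1)/\log_2p$ for odd $p$.

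Now suppose that $E$ is replaced by a torus. Then the bound $r\le k_o$ follows from rational homotopy theory \cite{AH}. The Borel construction has a Sullivan model, each odd generator of the model imposes one equation, and one counts equations. This argument needs strictly commutative cochains, which are not available in characteristic $p$. Hanke's approach is to use the forms of Cenkl--Porter \cite{CP}. They are commutative and carry a filtration whose terms compute mod $p$ cohomology as long as the filtration degree stays below $p$. His bound on $p$ grows with the dimension of $X$, and we are led to ask: how much of this filtration does the argument really use?

We will see that only the number of multiplications matters. If we build a model of $X$ together with its $E$-action, instead of a model of the Borel construction, then the classes of $H^*(E)$ use up no filtration at all, however large their degree. For odd spheres, this leads to the following.

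\begin{thm}\label{odd}
Let $p$ be an odd prime and $E=(\Z/p)^r$. Let $X$ be a finite $E$-CW complex such that $H^*(X;\F_p)$ is an exterior algebra on $k\ge1$ generators of odd degrees $n_1\le\dots\le n_k$. If
\begin{align}\label{oddbound}
p>\min\Big\{\sum_{j=1}^k\Big\lfloor\frac{n_j}{n_1}\Big\rfloor,\ 2^{k-1}\Big\},
\end{align}
then some isotropy group has rank at least $r-k$. In particular, $r\le k$ if the action is free.
\end{thm}

No assumption is made here on the action of $E$ on cohomology. When even spheres are present, we need in addition to eliminate the odd-degree classes of $H^*(E)$. This uses one more unit of filtration for each generator of the model.

\begin{thm}\label{general}
Let $E=(\Z/p)^r$, and let $X$ be a finite $E$-CW complex as in \eqref{product} with $n_1\ge2$. If
\begin{align}\label{genbound}
p>\frac{2k\,\max\{d,2n_k\}}{n_1-1}+1,
\end{align}
then some isotropy group has rank at least $r-k_o$. In particular, the largest rank of an elementary abelian $p$-group acting freely on a finite complex of this homotopy type is exactly $k_o$.
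\end{thm}

For $k\ge2$, the resulting bounds on $p$ are listed in Table \ref{Table1}. None of them involves the size of the dimensions, only their ratios. Theorem \ref{odd} contains Hanke's theorem for odd spheres. Theorem \ref{general} improves on it when $n_1$ is large compared with $k$, but does not contain it. We do not prove the full conjecture: our argument says nothing about the odd primes below these bounds.

\begin{table}[h]
\centering
{\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
Spheres & Dimensions & $r\le k_o$ holds for\\
\hline
odd & $n_k<2n_1$ & $p>k$\\
\hline
odd & $n_k\le\rho\,n_1$ & $p>\rho k$\\
\hline
any parity & $2\le n_1,\ n_k\le\rho\,n_1$ & $p>4\rho k^2+1$
\end{tabular}}
\caption{The rank conjecture for spheres of comparable dimensions.}\label{Table1}
\end{table}

We shall start in Section 2 with the Cenkl--Porter forms and use them to construct the weighted equivariant model. In Section 3, we show that for odd spheres the model is an iterated mapping cone. This proves Theorem \ref{odd}, and we also give some examples. Even spheres are treated in Section 4, where the model is mapped to an explicit test algebra.

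\section{Weighted equivariant models}

Throughout, $p$ is odd, $\F=\F_p$, and cohomology has coefficients in $\F$. Differentials have degree $+1$, and commutative means graded commutative.

\subsection{Preliminaries: forms of bounded weight}

Fix a projective resolution $(\PP,\partial)\to\F$ over $\F E$, placed in degrees $\le0$, and an element $\pi\in\PP^0$ mapping to $1$. For a complex $N$ of $\F E$-modules, let $H^*(E;N)$ be the cohomology of $\Hom_{\F E}(\PP,N)$. It depends only on the quasi-isomorphism type of $N$. If $H^i(N)=0$ for all $i<\delta$, then
\begin{align}\label{edge}
H^\delta(E;N)=H^\delta(N)^E.
\end{align}
For $a<p$, the symmetric power $\Sym^aN$ is a natural direct summand of $N^{\otimes a}$. Hence
\begin{align}\label{sym}
H^*(\Sym^aN)=\Sym^aH^*(N)\qquad\text{for }a<p.
\end{align}
We will also use the following theorem of Quillen \cite[Theorem 7.7]{Quillen}.

\begin{thm}[Quillen]\label{quillen}
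For a finite $E$-CW complex $X$, the order of the pole of $\sum_i\dim H^i_E(X)\,s^i$ at $s=1$ equals the largest rank of an isotropy group.
\end{thm}

\begin{defn}
A \textbf{filtered $E$-algebra} is a commutative differential graded algebra $A$ on which $E$ acts by automorphisms, together with invariant subcomplexes $F_0A\subset F_1A\subset\cdots$ exhausting $A$, such that $1\in F_0A$ and $F_qA\cdot F_{q'}A\subset F_{q+q'}A$. Maps of filtered $E$-algebras are equivariant and preserve the filtration.
\end{defn}

The next lemma is the de Rham theorem of Cenkl--Porter \cite{CP}. We include a proof for the coefficients and the equivariance that we need. Up to equivariant homotopy equivalence, we may take $X$ to be a finite simplicial complex with a simplicial action.

\begin{lem}\label{forms}
There is a filtered $E$-algebra $T$ such that $F_1T$ is the cellular cochain complex of an invariant subdivision of $X$, and $F_1T\to F_qT$ is a quasi-isomorphism for $1\le q<p$. The product $F_qT\otimes F_{q'}T\to F_{q+q'}T$ induces the cup product when $q,q'\ge1$ and $q+q'<p$.
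\end{lem}

\begin{proof}
Let $\mathcal V$ be the vertex set. Identify $X$ with the set of points of $[0,1]^{\mathcal V}$ whose support is a simplex and whose largest coordinate is $1$. This is an invariant union of faces of the cube.

Let $\Om$ be the algebra of polynomial forms over $\F$ in one variable $\lam$. Let $F_q\Om$ be spanned by $1$ and by $\lam^j,\lam^{j-1}d\lam$ for $1\le j\le q$. We define $T$ and $F_qT$ as the images of $\Om^{\otimes\mathcal V}$ and $(F_q\Om)^{\otimes\mathcal V}$ under restriction to the faces contained in $X$. The complex $F_1\Om$, with basis $1-\lam,\lam,d\lam$, is the cellular cochain complex of an interval. This identifies $F_1T$.

Let $I_q\subset F_q\Om$ consist of the forms restricting to zero at $\lam=0$ and $\lam=1$. For $q\ge1$, we have $F_q\Om=\F(1-\lam)\oplus\F\lam\oplus I_q$ as graded spaces. Therefore, in the skeleton filtration of $F_qT$, each $e$-dimensional face contributes a copy of $I_q^{\otimes e}$. For $q<p$, the integral $\int_0^1$ is defined on $I_q$, and it shows that $I_1=\F\,d\lam\to I_q$ is a quasi-isomorphism. So $F_1T\to F_qT$ is one as well.

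For the last statement, it suffices to take $q=q'=1$. On the interval, the wedge product and the cellular cup product differ by a chain map $F_1\Om\otimes F_1\Om\to I_2$. The source has cohomology only in degree $0$ and the target only in degree $1$, so this map is null-homotopic. The homotopy restricts to zero at the endpoints. Hence the resulting homotopy between the two products on the cube is compatible with restriction to faces, and descends to $T$.
\end{proof}

In particular, $H^*(E;F_qT)=H^*_E(X)$ for $1\le q<p$.

\subsection{Weights on the Sullivan model}

Suppose that $H^*(X)$ is isomorphic as an algebra to the cohomology of $S^{n_1}\times\dots\times S^{n_k}$, with generators $\sigma_j$ of degree $n_j$ and $\sigma_j^2=0$. We will work under one of the following two assumptions.
\begin{enumerate}
\item[(i)] All $n_j$ are odd, and each $\sigma_j$ is $E$-invariant modulo the subalgebra generated by $\sigma_1,\dots,\sigma_{j-1}$.
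\item[(ii)] $E$ acts trivially on $H^*(X)$.
\end{enumerate}
If all $n_j$ are odd, then (i) can always be arranged. Indeed, $E$ is a $p$-group, so its action on the indecomposables of each degree is unitriangular in a suitable basis.

Let $\La$ be the usual Sullivan model of the product of spheres, taken over $\F$. It is the free commutative algebra with a closed generator of degree $n_j$ for each $\sigma_j$, which we call \textit{spherical}, and with one further generator $y$, satisfying $dy=x^2$, for each even spherical generator $x$. List the generators as $u_1,\dots,u_m$ in order of increasing degree. Within a degree, the spherical generators come first, in the order of the $\sigma_j$. Note that $m\le2k$. We write $\La_j$ for the subalgebra generated by $u_1,\dots,u_j$, and set
\begin{align*}
e_j=\begin{cases}|u_j|&\text{if $u_j$ is spherical},\\ |u_j|+1&\text{otherwise}.\end{cases}
\end{align*}

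\begin{defn}
Assign positive integers $w_j$ to the generators $u_j$, and let the weight of a monomial be the sum of the weights of its factors. Let $q_j$ be the largest weight of a nonzero monomial of $\La_{j-1}$ of degree at most $e_j$. We call the weights \textbf{admissible} if $w_j\ge q_j$ for all $j$.
\end{defn}

For admissible weights, the monomials of weight at most $q$ span a subcomplex $F_q\La_j$. We will repeatedly use the following observation. If all monomials of $\La_j$ of degree at most $e$ have weight at most $q$, then
\begin{align}\label{range}
H^i(F_q\La_j)=H^i(\La_j)\qquad\text{for }i\le e.
\end{align}

\subsection{The equivariant model}

To make the model equivariant, we replace each generator $u_j$ by a copy $\PP u_j$ of the resolution $\PP$, shifted so that $\pi u_j$ has degree $|u_j|$. All its elements are given weight $w_j$. Let
\begin{align*}
Z_0=\F,\qquad Z_j=Z_{j-1}\otimes\Sym(\PP u_j),
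\end{align*}
with the diagonal action of $E$ and the filtration by weight.

\begin{prop}\label{model}
Assume {\rm(i)} or {\rm(ii)}, and let the weights be admissible with all $w_j<p$. Then the $Z_j$ carry compatible differentials making them filtered $E$-algebras, and there are compatible maps of filtered $E$-algebras $\phi:Z_j\to T$ and non-equivariant filtered maps of differential algebras $\iota:\La_j\to Z_j$, with the following properties.
\begin{enumerate}
\item[\rm(a)] On $\PP u_j$, we have $d=\partial+\alpha_j$, where $\alpha_j$ takes values in $F_{q_j}Z_{j-1}$. Moreover, $\iota(u_j)-\pi u_j\in Z_{j-1}$.
\item[\rm(b)] $\iota:F_q\La_j\to F_qZ_j$ is a quasi-isomorphism for every $q<p$.
\item[\rm(c)] For spherical $u_j$, the cocycle $\phi\iota(u_j)\in F_{w_j}T$ represents the corresponding generator of $H^*(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that everything has been constructed for $j-1$. Write $\delta=|u_j|$ and $N=F_{q_j}Z_{j-1}$. Let $\CH^*$ be the cohomology of the mapping cone of $\phi:N\to F_{w_j}T$. Its classes are represented by pairs $(a,b)$ with $da=0$ and $db=\phi a$, and there is an exact sequence of $E$-modules
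\begin{align}\label{les}
H^i(N)\to H^i(X)\to\CH^i\to H^{i+1}(N)\to H^{i+1}(X).
\end{align}
By (b) and \eqref{range}, we have $H^i(N)=H^i(\La_{j-1})$ for $i\le e_j$. By (c) and Lemma \ref{forms}, the map to $H^i(X)$ in these degrees sends each monomial in the spherical generators to the corresponding product of the $\sigma$'s.

The algebra $H^*(\La_{j-1})$ is a tensor product of exterior algebras and of factors $\F[x]/(x^2)$ or $\F[x]$. A factor $\F[x]$ occurs only if the corresponding $y$ has not yet been adjoined, and then $|x^2|\ge\delta+1$. Also, all spherical generators of degree less than $\delta$ have been adjoined. Hence $H^i(N)\to H^i(X)$ is surjective for $i<\delta$ and injective for $i\le\delta$, so that
\begin{align}\label{vanish}
\CH^i=0\qquad\text{for }i<\delta.
\end{align}
We next choose an invariant class $[(a_0,b_0)]\in\CH^\delta$.

\textbf{Case 1:} $u_j$ is spherical. Let $a_0=0$, and let $b_0$ represent the corresponding generator $\sigma$ of $H^*(X)$. By (i) or (ii), the class $\sigma$ is invariant modulo the image of $H^\delta(N)$. So its image in $\CH^\delta$ is invariant.

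\textbf{Case 2:} $du_j=x^2$, with $x=u_l$. We are then under assumption (ii). All spherical generators of degree $\delta$ have been adjoined, so \eqref{les} identifies $\CH^\delta$ with the kernel of $H^{\delta+1}(N)\to H^{\delta+1}(X)$. Let $a_0=\iota(x)^2$. It lies in $N$ because $x^2$ has degree $e_j$, and its class lies in this kernel. Choose $b_0$ with $db_0=\phi a_0$.

To check invariance, note that every monomial of $\La_l$ of degree at most $|x|$ has weight at most $w_l$. Thus $H^{|x|}(F_{w_l}Z_l)=H^{|x|}(\La_l)$ injects into $H^{|x|}(X)$. It follows that for each $g\in E$, the cocycles $g\,\iota(x)$ and $\iota(x)$ are cohomologous in $F_{w_l}Z_l$. Their squares are then cohomologous in $F_{2w_l}Z_l\subset N$.

In both cases, \eqref{edge} and \eqref{vanish} show that $[(a_0,b_0)]$ lifts to the equivariant cohomology of the cone. This gives equivariant maps $\alpha_j:\PP u_j\to N$ and $\psi:\PP u_j\to F_{w_j}T$, of degrees $1$ and $0$, such that
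\begin{align*}
d\alpha_j+\alpha_j\partial=0,\qquad d\psi-\psi\partial=\phi\,\alpha_j,
\end{align*}
and such that
\begin{align*}
\alpha_j(\pi u_j)=a_0+d\beta,\qquad \psi(\pi u_j)=b_0+\phi\beta+d\gamma
\end{align*}
for some $\beta\in N$ and $\gamma\in F_{w_j}T$. We set $d=\partial+\alpha_j$ and $\phi=\psi$ on $\PP u_j$, and $\iota(u_j)=\pi u_j-\beta$. Then $d^2=0$, the map $\phi$ commutes with $d$, and
\begin{align*}
d\,\iota(u_j)=a_0,\qquad \phi\iota(u_j)=b_0+d\gamma.
\end{align*}
This gives (a) and (c).

For (b), filter both sides by the number $a$ of factors from $\F u_j$ and $\PP u_j$, respectively. On the graded pieces, $\iota$ is the map
\begin{align}\label{pieces}
F_{q-aw_j}\La_{j-1}\otimes\Sym^a(\F u_j)\longrightarrow F_{q-aw_j}Z_{j-1}\otimes\Sym^a(\PP u_j).
\end{align}
Only $a\le q<p$ occurs, so this is a quasi-isomorphism by induction and \eqref{sym}.
\end{proof}

\section{Products of odd spheres}

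In this section all $n_j$ are odd, so that $\La$ is the exterior algebra on $u_1,\dots,u_k$. We take the smallest admissible weights, $w_j=\max\{1,q_j\}$, and let $W=w_1+\dots+w_k$. Theorem \ref{odd} will follow from an inequality of Poincar\'e series.

\begin{prop}\label{series}
If $p>W$, then for $0<s<1$,
\begin{align}\label{ineq}
\sum_i\dim H^i_E(X)\,s^i\ \ge\ \frac{(1-s^{n_1+1})\cdots(1-s^{n_k+1})}{(1-s)^r}.
\end{align}
\end{prop}

\begin{proof}
Let $A_j=F_WZ_j$. Every monomial of $\La_j$ has weight at most $w_1+\dots+w_j$. Hence Proposition \ref{model} gives $H^*(A_j)=\La_j$, and shows that both
\begin{align*}
F_{W-w_j}Z_{j-1}\longrightarrow A_{j-1}\qquad\text{and}\qquad \phi:A_k\longrightarrow F_WT
\end{align*}
are quasi-isomorphisms.

Let $G_j\subset A_j$ be the subcomplex of elements having at most one factor from $\PP u_j$. Since $u_j$ is odd, the pieces on the right of \eqref{pieces} are acyclic for $2\le a<p$. So $G_j\to A_j$ is a quasi-isomorphism. On the other hand, there is a short exact sequence
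\begin{align*}
0\longrightarrow A_{j-1}\longrightarrow G_j\longrightarrow F_{W-w_j}Z_{j-1}\otimes\PP u_j\longrightarrow0,
\end{align*}
whose last term is equivariantly quasi-isomorphic to $A_{j-1}$ shifted up by $n_j$. In other words, $A_j$ is the mapping cone of a self-map of $A_{j-1}$ of degree $n_j+1$. We obtain exact sequences
\begin{align}\label{gysin}
H^{i-n_j-1}(E;A_{j-1})\longrightarrow H^i(E;A_{j-1})\longrightarrow H^i(E;A_j).
\end{align}

Let $P_j(s)=\sum_i\dim H^i(E;A_j)\,s^i$. This series converges for $0<s<1$, because $H^*(A_j)$ is finite-dimensional and lies in non-negative degrees. By \eqref{gysin},
\begin{align*}
P_j(s)\ \ge\ (1-s^{n_j+1})\,P_{j-1}(s).
\end{align*}
Since $P_0(s)=(1-s)^{-r}$ and $H^*(E;A_k)=H^*_E(X)$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
We first bound $W$. By induction, $w_j\le\lfloor n_j/n_1\rfloor$. Indeed, a monomial $u_{i_1}\cdots u_{i_a}\in\La_{j-1}$ of degree at most $n_j$ has weight at most
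\begin{align*}
\Big\lfloor\frac{n_{i_1}}{n_1}\Big\rfloor+\dots+\Big\lfloor\frac{n_{i_a}}{n_1}\Big\rfloor\ \le\ \Big\lfloor\frac{n_j}{n_1}\Big\rfloor.
\end{align*}
Also, $w_1=1$ and $w_j\le w_1+\dots+w_{j-1}$ for $j\ge2$, so $W\le2^{k-1}$. Thus \eqref{oddbound} implies $p>W$.

The right side of \eqref{ineq} is asymptotic to a positive multiple of $(1-s)^{k-r}$ as $s\to1$. By Theorem \ref{quillen}, some isotropy group has rank at least $r-k$.
\end{proof}

Letting $s\to1$ in \eqref{ineq} also gives information on the actions of maximal rank.

\begin{cor}
Under the hypotheses of Theorem \ref{odd}, if $r=k$ and the action is free, then
\begin{align*}
\dim H^*(X/E)\ \ge\ (n_1+1)\cdots(n_k+1).
\end{align*}
Equality holds when $X/E$ is a product of lens spaces.
\end{cor}

Since only the cohomology ring of $X$ is used, Theorem \ref{odd} applies to spaces other than products of spheres.

\begin{ex}
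The Stiefel manifold $U(n)/U(n-k)$ has exterior cohomology with generators in degrees $2(n-k)+1,\dots,2n-1$. If $n\ge2k-1$, the largest of these is less than twice the smallest. So for every odd prime $p>k$, a group $(\Z/p)^r$ acting freely and smoothly on it has $r\le k$. The diagonal torus of $U(k)$ shows that $r=k$ is attained. The same holds for $Sp(n)/Sp(n-k)$ with $n\ge2k-1$.
\end{ex}

\begin{ex}
For $SU(n)$, the degrees are $3,5,\dots,2n-1$, and their sum is $n^2-1$. Hence, for odd $p>(n^2-1)/3$, no elementary abelian $p$-group of rank $n$ acts freely and smoothly on the manifold $SU(n)$.
\end{ex}

\section{Products containing even spheres}

An even sphere contributes a variable and an equation to the rational argument, and these should cancel. To carry out this count in characteristic $p$, we will map the model to an algebra whose equivariant cohomology behaves like a commutative ring concentrated in even degrees.

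\subsection{A test algebra}

Write $E=\langle g_1\rangle\times\dots\times\langle g_r\rangle$. Let $R$ be a finitely generated connected commutative graded algebra, concentrated in even degrees, with chosen elements $z_1,\dots,z_r$ of degree two. We let $E$ act trivially on $R$.

For each $i$, take variables $\tau_i$ and $b_{il}$ of degree $0$ and $c_{il}$ of degree $1$, where $l\in\Z/p$. Let $\CS(R)$ be the free commutative $R$-algebra on these variables, modulo the relations $\sum_lb_{il}=1$. Its differential is the $R$-linear derivation with
\begin{align*}
d\tau_i=0,\qquad db_{il}=c_{i,l-1}-c_{il},\qquad dc_{il}=z_i.
\end{align*}
The element $g_i$ acts by
\begin{align*}
\tau_i\mapsto\tau_i+1,\qquad b_{il}\mapsto b_{i,l+1},\qquad c_{il}\mapsto c_{i,l+1},
\end{align*}
and fixes the variables with a different first index. Let $\CS(q,q')$ be spanned over $R$ by the monomials which, for each $i$, have degree at most $q$ in $\tau_i$ and at most $q'$ in the $b_{il}$ and $c_{il}$ together. Setting $F_q\CS(R)=\CS(q,q)$ makes $\CS(R)$ a filtered $E$-algebra, functorial in $R$.

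Let $t_i\in H^2(E)$ be inflated from a generator of $H^2(\langle g_i\rangle)$.

\begin{lem}\label{test}
With a suitable normalization of the $t_i$, the following hold.
\begin{enumerate}
\item[\rm(a)] For $1\le q\le p-2$, the map $R\to H^*(E;F_q\CS(R))$, $f\mapsto f\cdot1$, is injective, and $t_i\cdot1=z_i\cdot1$.
\item[\rm(b)] For $0\le q\le p-3$, the image of $H^*(E;F_q\CS(R))\to H^*(E;F_{q+1}\CS(R))$ is contained in $R\cdot1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M_i$ be the span of the $b_{il}$ and $c_{il}$, with only the differential $db_{il}=c_{i,l-1}-c_{il}$. It is the cochain complex of a circle on which $g_i$ acts freely, and it contains $\F=\F\cdot1$. The cohomology of $M_i/\F$ is one-dimensional and lies in degree one.

Filter $\CS(q,q')/\CS(q,1)$ by total degree in the $b$'s and $c$'s. The term $dc_{il}=z_i$ disappears on the graded pieces. Each piece is a sum of tensor products having a factor $\Sym^a(M_i/\F)$ with $2\le a\le q'$, and this factor is acyclic for $q'<p$ by \eqref{sym}. Hence
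\begin{align}\label{reduce}
\CS(q,1)\longrightarrow\CS(q,q')\quad\text{is a quasi-isomorphism for }1\le q'<p.
\end{align}

Let $J_i^q$ denote the polynomials in $\tau_i$ of degree at most $q$. As a graded module, $\CS(q,1)=R\otimes\bigotimes_i(J_i^q\otimes M_i)$. It is bounded below and free, hence injective, over $\F E$. So $H^*(E;\CS(q,1))$ is the cohomology of its invariants.

The invariants of $J_i^q\otimes M_i$ are the elements $\sum_lg_i^lf\otimes b_{il}$ and $\sum_lg_i^lf\otimes c_{il}$, with $f\in J_i^q$. Their differentials are
\begin{align*}
\sum_lg_i^l(g_if-f)\otimes c_{il}\qquad\text{and}\qquad z_i\sum_lg_i^lf\otimes1.
\end{align*}
The second vanishes for $q\le p-2$, since $\sum_lg_i^l=(g_i-1)^{p-1}$ and $g_i-1$ lowers the degree of a polynomial. Therefore, for $q\le p-2$,
\begin{align}\label{invariants}
\CS(q,1)^E\ \cong\ R\otimes\bigotimes_{i=1}^r\Big[J_i^q\xrightarrow{\ g_i-1\ }J_i^q\Big].
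\end{align}
Each bracket has $H^0=\F\cdot1$ and $H^1=J_i^q/J_i^{q-1}$. This gives the injectivity in (a). The inclusion $J_i^q\subset J_i^{q+1}$ induces zero on $H^1$. Together with \eqref{reduce} and the inclusions $\CS(q,q)\subset\CS(q,q+1)\subset\CS(q+1,q+1)$, this gives (b).

Finally, consider the subcomplex $R\otimes M_i\subset F_1\CS(R)$. Its quotient by $R$ is quasi-isomorphic to $R$ shifted up by one. The connecting homomorphism sends the generator to $z_i\pm\kappa_i$, where $\kappa_i$ is the Yoneda class of
\begin{align*}
0\to\F\to M_i^0\to M_i^1\to\F\to0.
\end{align*}
This class generates $H^2(\langle g_i\rangle)$, and we take $t_i=\mp\kappa_i$.
\end{proof}

\subsection{The rank bound}

We now give a proof of Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{general}]
Let $k_e=k-k_o$. The proof has four steps.

\textbf{Step 1:} The weights. By \eqref{genbound}, we have $p>k+1$. Since $GL_k(\Z)$ then has no element of order $p$, the group $E$ acts trivially on the indecomposables of $H^*(X;\Z)$. Its action on the torsion-free group $H^*(X;\Z)$ is thus unipotent of finite order, and hence trivial. So assumption (ii) holds.

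Choose the admissible weights $w_j=q_j+1$. We claim that
\begin{align}\label{wbound}
w_j\ \le\ j\,\frac{|u_j|-1}{n_1-1}.
\end{align}
Let $u_{i_1}\cdots u_{i_a}$ be a monomial of $\La_{j-1}$ of degree at most $e_j\le|u_j|+1$. Then
\begin{align*}
(|u_{i_1}|-1)+\dots+(|u_{i_a}|-1)\ \le\ |u_j|-1.
\end{align*}
For $a\ge2$ this follows from the bound on the degree, and for $a=1$ from the ordering of the generators. By induction, the monomial has weight at most $(j-1)(|u_j|-1)/(n_1-1)$. Since $|u_j|\ge n_1$, this proves \eqref{wbound}.

Let $W$ be the maximum of the $w_j$ and of the weights of all monomials of degree at most $d$. There are at most $2k$ generators, all of degree less than $2n_k$. So \eqref{wbound} and \eqref{genbound} give $W\le p-2$. Let $Z=Z_m$ be the model of Proposition \ref{model}.

\textbf{Step 2:} A map to the test algebra. We construct rings $R_j$ and maps of filtered $E$-algebras $\epsilon:Z_j\to\CS(R_j)$, starting from the polynomial ring $R_0=\F[z_1,\dots,z_r]$.

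Suppose that $\epsilon$ is defined on $Z_{j-1}$. Then $\epsilon\alpha_j$ represents a class in $H^{|u_j|+1}(E;F_{q_j}\CS(R_{j-1}))$. By Lemma \ref{test}(b), its image in $F_{w_j}\CS(R_{j-1})$ is the class $f_j\cdot1$ for some $f_j\in R_{j-1}$ of degree $|u_j|+1$. To extend $\epsilon$ over $Z_j$, we need an equivariant map $\psi:\PP u_j\to F_{w_j}\CS(R_j)$ with
\begin{align}\label{null}
d\psi-\psi\partial=\epsilon\alpha_j.
\end{align}

If $u_j$ is odd, let $R_j=R_{j-1}/(f_j)$. The class becomes zero over $R_j$, so \eqref{null} has a solution.

If $u_j$ is even, then $f_j=0$, as it has odd degree. So \eqref{null} has a solution $\psi_0$ over $R_{j-1}$. We let $R_j=R_{j-1}[\chi_j]$, with $|\chi_j|=|u_j|$, and take for $\psi$ the sum of $\psi_0$ and of $\chi_j$ times the augmentation of $\PP$.

In the end we obtain $\epsilon:Z\to\CS(R)$, where $R=R_m$. There are $k_e$ even generators and $k$ odd ones. Hence $R$ is the quotient of a polynomial ring in $r+k_e$ variables by $k$ homogeneous elements of positive degree, and Krull's theorem gives
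\begin{align}\label{krull}
\dim R\ \ge\ r+k_e-k\ =\ r-k_o.
\end{align}

\textbf{Step 3:} $R$ is finite over $\F[z_1,\dots,z_r]$. Let $\bar R=R/(z_1,\dots,z_r)$, with zero differential. There is a non-equivariant map of differential algebras $\eta:\CS(R)\to\bar R$ which sends each $b_{i0}$ to $1$, and sends the other $b_{il}$ and all $c_{il}$ and $\tau_i$ to $0$.

Let $u_j$ be even. By Proposition \ref{model}(a) and the construction of $\psi$,
\begin{align*}
\eta\epsilon\iota(u_j)=\chi_j+h_j,
\end{align*}
where $h_j$ is a polynomial without constant term in the earlier $\chi$'s. Since $u_j^2$ is exact in $\La$, we have $(\chi_j+h_j)^2=0$ in $\bar R$. By induction, every $\chi_j$ is nilpotent in $\bar R$. Thus $\bar R$ is finite-dimensional, and the claim follows from the graded Nakayama lemma. By \eqref{krull}, the image $R'$ of $\F[z_1,\dots,z_r]$ in $R$ has Krull dimension at least $r-k_o$.

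\textbf{Step 4:} Comparison with $X$. Let $A\subset F_WZ$ be the subcomplex consisting of everything in degrees less than $d$ and the cocycles in degree $d$. By the choice of $W$, together with \eqref{range} and Proposition \ref{model}, the map $\phi:A\to F_WT$ is a quasi-isomorphism. The unit lies in $A$, so the map $H^*(E)\to H^*(E;F_W\CS(R))$ factors as
\begin{align*}
H^*(E)\longrightarrow H^*_E(X)\cong H^*(E;A)\xrightarrow{\ \epsilon\ }H^*(E;F_W\CS(R)).
\end{align*}
By Lemma \ref{test}(a), this composite maps $\F[t_1,\dots,t_r]$ onto a copy of $R'$. Hence $\dim H^i_E(X)\ge\dim R'^{\,i}$ for all $i$. The Poincar\'e series of $H^*_E(X)$ therefore has a pole of order at least $r-k_o$ at $s=1$, and Theorem \ref{quillen} provides an isotropy group of at least this rank.

For a free action, we conclude that $r\le k_o$. The product of the standard actions on the odd spheres shows that $r=k_o$ occurs.
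\end{proof}

If $k\ge2$ and $n_k\le\rho\,n_1$, then $\max\{d,2n_k\}\le\rho kn_1\le2\rho k(n_1-1)$. This gives the last line of Table \ref{Table1}.

\begin{rmk}
The restriction on $p$ cannot be removed from this argument by a change of coefficients or of resolution. It enters through \eqref{sym} and Lemma \ref{forms}, and both fail in weight $p$, where Steenrod operations appear. It also enters through \eqref{invariants}, where the norm of $J_i^{p-1}$ is nonzero. The remaining odd primes would require control of these terms.
\end{rmk}

\end{document}
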